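\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,dsfont,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\ii}{\infty}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\1}{\mathds 1}
\newcommand{\gH}{\mathfrak H}
\newcommand{\gK}{\mathfrak K}
\newcommand{\gS}{\mathfrak S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ls}{\lesssim}
\newcommand{\norm}[1]{\left\|#1\right\|}
\renewcommand{\hat}{\widehat}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks[1]

\title[The Hartree equation for a condensed Bose gas]{The Hartree equation for a condensed Bose gas. Damping and scattering in 3D}
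\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the three-dimensional Hartree equation near the homogeneous equilibria of the Bose gas at and below its critical temperature. These states consist of a constant condensate and of a thermal cloud with an unbounded momentum distribution. For repulsive short range interactions of arbitrary strength, we prove that they are asymptotically stable. The thermal cloud scatters in a Schatten space. The condensate converges strongly to its constant value, because its excitations are absorbed by the cloud through Landau damping.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article deals with the large-time behavior of an infinite Bose gas containing a condensate. In Hartree theory, the gas is described by the wave function $\psi$ of the condensate and by the density matrix $\gamma$ of the other particles, which solve
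\begin{equation}\label{eq:Hartree}
\left\{\begin{array}{rcl}
i\partial_t\psi&=&(-\Delta+V)\psi,\\
i\partial_t\gamma&=&[-\Delta+V,\gamma],\\
V&=&w*\big(|\psi|^2+\rho_\gamma-\rho\big).
\end{array}\right.
\end{equation}
Here $\gamma(t)$ is a self-adjoint operator on $L^2(\R^3)$ with density $\rho_\gamma(t,x)=\gamma(t,x,x)$, and $w$ is the pair interaction. The constant $\rho$ is the density at infinity; subtracting it only changes the phase of $\psi$. The system is the usual Hartree equation for the full density matrix $|\psi\rangle\langle\psi|+\gamma$.

The homogeneous equilibrium at temperature $T>0$ depends on the position of $\rho$ relative to the critical density $\rho_T=\zeta(3/2)(T/4\pi)^{3/2}$. There are three cases:

\smallskip
\noindent$\bullet$ the \emph{normal phase} $\rho<\rho_T$, with a chemical potential $\mu<0$:
\begin{equation}\label{eq:normal}
\psi=0,\qquad \gamma=\frac1{e^{(-\Delta-\mu)/T}-1};
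\end{equation}
\noindent$\bullet$ the \emph{critical point} $\rho=\rho_T$:
\begin{equation}\label{eq:critical}
\psi=0,\qquad \gamma=\gamma_T:=\frac1{e^{-\Delta/T}-1};
\end{equation}
\noindent$\bullet$ the \emph{condensed phase} $\rho=\rho_T+\rho_0$, with $\rho_0>0$:
\begin{equation}\label{eq:condensed}
\psi=\sqrt{\rho_0},\qquad \gamma=\gamma_T.
\end{equation}

The normal phase is well understood. Lewin and Sabin constructed global solutions near homogeneous states in~\cite{LS1}, and proved asymptotic stability in dimension 2 in~\cite{LS2}. Higher dimensions were treated by Chen, Hong and Pavlovi\'c~\cite{CHP}, by Collot and de Suzzoni~\cite{CdS1,CdS2} and by Hadama~\cite{Had}. Borie, Hadama and Sabin~\cite{BHS} reached the critical regularity in all dimensions $d\ge3$. Pointwise decay is proved in~\cite{You,Smith}, and exchange terms are included in~\cite{CDSM,NY}. These works assume a bounded momentum distribution and a uniform linear stability condition of Penrose type. The first assumption fails for~\eqref{eq:critical} and~\eqref{eq:condensed}, and the second one fails for~\eqref{eq:condensed} as well. To our knowledge, the stability of these two states was open.

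If the cloud is absent, then~\eqref{eq:Hartree} is a nonlocal Gross--Pitaevskii equation. For a contact interaction, small perturbations of the constant are known to scatter under an assumption of spatial decay~\cite{GNT} or of angular regularity~\cite{GHN}. They spread out as sound waves and keep their energy. At positive temperature, sound waves are instead expected to give their energy to the cloud. This \emph{Landau damping of phonons} is classical in physics~\cite{HM,SK,PS}; see~\cite{DP} for a recent mathematical study of the damping rates in perturbation theory.

We prove here that~\eqref{eq:critical} and~\eqref{eq:condensed} are asymptotically stable for the nonlinear equation~\eqref{eq:Hartree}, and that the damping does take place. The cloud evolves freely for large times, whereas
$$\psi(t)\underset{t\to\pm\ii}{\longrightarrow}\sqrt{\rho_0}$$
\emph{strongly}, in a norm which is conserved by the free Schr\"odinger flow. We follow the main idea of~\cite{LS2}, which is to invert the linear response of the gas as a space-time Fourier multiplier, and then to apply a fixed point argument in Strichartz spaces.

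The next section contains the theorem and an outline of its proof. Section~\ref{sec:linear} is devoted to the linear response and Section~\ref{sec:higher} to the nonlinear terms. The proof is completed in Section~\ref{sec:proof}.

\section{Main result}

We denote by $\gS^q$ the Schatten spaces over $L^2(\R^3)$. Our Fourier transform is $\hat f(k)=\int f(x)e^{-ik\cdot x}dx$, and we measure the condensate with the dual norms
$$\norm f_{\cH}^2=\int_{\R^3}\frac{|k|}{1+|k|}|\hat f(k)|^2\,dk,\qquad \norm f_{\cH'}^2=\int_{\R^3}\frac{1+|k|}{|k|}|\hat f(k)|^2\,dk.$$
By the Sobolev inequality, $L^2\cap L^{3/2}\subset\cH'$ and $\cH\subset L^2+L^3$. The potential $w$ is real and even, $\hat w$ is smooth, and
\begin{equation}\label{eq:w}
\hat w(0)>0,\qquad \hat w>0\ \text{a.e.},\qquad |\partial^\alpha\hat w(k)|\le \frac{C_\alpha}{(1+|k|)^{2+|\alpha|}}\quad\text{for all }\alpha.
\end{equation}
In particular $w\in L^1$. Examples are all positive multiples of Yukawa potentials and of Gaussians, and all $w\in C_c^\ii$ with $\hat w\ge0$ and $\int w>0$.

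We first explain what we call a solution. Let $\rho_0\ge0$ and $\rho=\rho_T+\rho_0$. The initial datum is
\begin{equation}\label{eq:data}
\psi(0)=\sqrt{\rho_0}\,(1+u_0),\qquad \gamma(0)=\gamma_T+Q_0,
\end{equation}
where $u_0\in L^2$ and $Q_0=\sum_j\lambda_j|f_j\rangle\langle f_j|\in\gS^{6/5}$, with $\lambda_j\in\R$ and $(f_j)$ orthonormal. A real potential $V\in L^2_{\rm loc}(\R,L^2\cap L^3)$ generates a unitary propagator $U_V(t,s)$, see~\cite{Yaj}, and we write $U_V(t)=U_V(t,0)$. For $p\in\R^3$, let $u$ and $v_p$ be the solutions in $C^0_tL^2_x\cap L^4_{t,\rm loc}L^3_x$ of
\begin{equation}\label{eq:uv}
\begin{aligned}
(i\partial_t+\Delta)u&=V(1+u),&\qquad u(0)&=u_0,\\
(i\partial_t+\Delta+2ip\cdot\nabla)v_p&=V(1+v_p),& v_p(0)&=0.
\end{aligned}
\end{equation}
The plane wave $e^{ip\cdot x}$ then evolves into $e_p(1+v_p)$, where $e_p=e^{ip\cdot x-it|p|^2}$. Since
$$\gamma_T=\int_{\R^3}|e^{ip\cdot x}\rangle\langle e^{ip\cdot x}|\,d\nu(p),\qquad d\nu(p)=\frac{1}{(2\pi)^3}\frac{dp}{e^{|p|^2/T}-1},\qquad \nu(\R^3)=\rho_T,$$
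the density of $\gamma(t)=U_V(t)\gamma(0)U_V(t)^*$ is
$$\rho_\gamma=\int_{\R^3}|1+v_p|^2\,d\nu(p)+\sum_j\lambda_j|U_V(t)f_j|^2 .$$
We say that $\psi=\sqrt{\rho_0}(1+u)$ and $\gamma$ solve~\eqref{eq:Hartree} if its third line holds. When $\rho_0=0$, the function $u$ plays no role and is omitted everywhere.

\begin{theorem}[Damping and scattering in 3D]\label{thm:main}
Let $T>0$, $\rho_0\ge0$, and let $w$ satisfy~\eqref{eq:w}. There are $\epsilon_0,C>0$ with the following property. If
$$\epsilon:=\norm{u_0}_{\cH'}+\norm{Q_0}_{\gS^{6/5}}\le\epsilon_0,$$
then~\eqref{eq:Hartree} has a unique global solution with initial datum~\eqref{eq:data}, and
\begin{equation}\label{eq:stability}
\norm V_{L^2(\R,H^{-1/2}\cap L^3)}+\sup_{t\in\R}\norm{\psi(t)-\sqrt{\rho_0}}_{\cH}\le C\epsilon .
\end{equation}
The condensate relaxes strongly:
\begin{equation}\label{eq:damping}
\lim_{t\to\pm\ii}\norm{\psi(t)-\sqrt{\rho_0}}_{\cH}=0 .
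\end{equation}
The cloud scatters: there are unitary operators $\cW_\pm\in1+\gS^6$ such that, with $\gamma_\pm=\cW_\pm\gamma(0)\cW_\pm^*$,
\begin{equation}\label{eq:scattering}
\lim_{t\to\pm\ii}\norm{e^{-it\Delta}(\gamma(t)+i)^{-1}e^{it\Delta}-(\gamma_\pm+i)^{-1}}_{\gS^6}=0 .
\end{equation}
Moreover, $\gamma(t)\to\gamma_T$ in the strong resolvent sense as $t\to\pm\ii$.
\end{theorem}

Some comments are in order.

There is no restriction on the strength of $w$, on the temperature or on the condensate fraction, although $\epsilon_0$ depends on them. The perturbation needs no spatial weight and no derivative, and it may contain infinitely many particles. Resolvents appear in~\eqref{eq:scattering} because $\gamma_T$ is unbounded.

The limit~\eqref{eq:damping} implies that the part of $\psi(t)$ with frequencies $|k|\ge\kappa$ tends to zero in $L^2$, for every $\kappa>0$. Dispersion alone cannot have this effect, since without the cloud the linearized equation conserves the energy of each mode.

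The theorem does not cover the contact interaction $w=\delta$, for which our treatment of high frequencies loses derivatives. Neither does it include the exchange and pairing terms of the Hartree--Fock--Bogoliubov equations~\cite{BBCFS}. We have not optimized the Schatten exponents.

\medskip

Let us describe the proof. As in~\cite{CdS1,CdS2}, we regard the cloud as one Hilbert-valued function, namely $v=(v_p)$ with values in $\gH=L^2(\R^3,d\nu)$. The equation for the potential reads
\begin{equation}\label{eq:V}
V=w*\Big(2\rho_0\Re u+2\Re\int v_p\,d\nu+\rho_0|u|^2+|v|_\gH^2+\sum_j\lambda_j|U_Vf_j|^2\Big).
\end{equation}
The first two terms are linear in the perturbation and are not small. Their response to $V$ is a Fourier multiplier $-m(\omega,k)$, and solving for $V$ amounts to applying
\begin{equation}\label{eq:R}
\boxed{R(\omega,k)=\frac{\hat w(k)}{1+\hat w(k)\,m(\omega,k)}.}
\end{equation}
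In~\cite{LS2}, both $m$ and $(1+\hat wm)^{-1}$ are bounded, and one can work with $V\in L^2_{t,x}$. Two new difficulties arise here.

The first is that $m$ is infinite on the paraboloids $\omega=\pm|k|^2$, because of the condensate and of the slow particles of the cloud. Correspondingly, our estimate of the nonlinear response of $\gamma_T$ needs a weight $\Lambda(\omega,k)$ which blows up on these surfaces. The key observation is that $|R|\le C\Lambda^{-2}$. In other words, the gas screens the potential exactly where its own response is singular.

The second is that $\inf|1+\hat wm|=0$ when $\rho_0>0$. For large $k$ the condensate carries a weakly damped mode near $\omega=|k|^2+\rho_0\hat w(k)$. We compare it with an explicit damped Schr\"odinger equation. The damping rate is not smooth enough for stationary phase, so we obtain Strichartz estimates from bounds on the $2$-variation in time, which can be proved for each $k$ separately.

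The operator $Q_0$ is handled with the following result of Frank, Lewin, Lieb and Seiringer, which we state for the exponents that we use.

\begin{theorem}[{\cite[Thm. 1 and 3]{FLLS}}]\label{thm:FLLS}
For every orthonormal system $(f_j)$ in $L^2(\R^3)$,
\begin{equation}\label{eq:ONS}
\Big\|\sum_j|\lambda_j|\,|e^{it\Delta}f_j|^2\Big\|_{L^2_tL^{3/2}_x}\le C\norm{\lambda}_{\ell^{6/5}}.
\end{equation}
If $V$ is real and $\norm V_{L^2_tL^3_x}\le1$, then for $s\le t$
\begin{equation}\label{eq:wave}
\norm{e^{-it\Delta}U_V(t,s)e^{is\Delta}-1}_{\gS^6}\le C\norm V_{L^2([s,t],L^3)}.
\end{equation}
\end{theorem}

From now on we consider $t\ge0$. We extend all unknowns by zero for $t<0$, and call such functions \emph{causal}. The constants in $\ls$ and $\simeq$ may depend on $T$, $\rho_0$ and $w$.

\section{Linear response theory}\label{sec:linear}

\subsection{Computation of the linear response}

We introduce the retarded propagators
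$$GF(t)=-i\int_{-\ii}^te^{i(t-s)\Delta}F(s)\,ds,\qquad (\cG\Phi)_p=\overline{e_p}\,G(e_p\Phi_p),$$
where scalar functions are identified with $\gH$-valued ones that do not depend on $p$. For the space-time transform $\hat F(\omega,k)=\iint e^{i\omega t-ik\cdot x}F\,dt\,dx$, causal functions correspond to holomorphic functions on $\C_+=\{\Im\omega>0\}$. We set
$$W=\hat w(k),\qquad a=\omega-|k|^2,\qquad b=\omega+|k|^2,\qquad z_-=\frac a{2|k|},\qquad z_+=\frac b{2|k|},$$
and, for real $\omega$,
$$z=\min|z_\pm|=\frac{\big||\omega|-|k|^2\big|}{2|k|},\qquad Z=\max|z_\pm|=\frac{|\omega|+|k|^2}{2|k|}.$$
Thus $|k|/2\le Z\le z+|k|$. We often use the function
$$\ell(s)=1+\max(0,-\log|s|),$$
which satisfies $\ell(st)\le\ell(s)\ell(t)$ and $|s|\ell(s)\le1+|s|$.

The marginal of $\nu$ in any direction has the density
$$\varphi(s)=-\frac T{8\pi^2}\log\big(1-e^{-s^2/T}\big).$$
It is even and decays fast, $\varphi'<0$ on $(0,\ii)$, and $\varphi\simeq\ell$ on $[-1,1]$. Let $H(\zeta)=\int\varphi(s)(\zeta-s)^{-1}ds$ for $\zeta\in\C_+$. On the real axis we always take boundary values from $\C_+$.

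The symbol of $V\mapsto(\cG V)_p$ is $(a-2p\cdot k)^{-1}$. For real $V$, that of $V\mapsto\overline{(\cG V)_p}$ is $-(b-2p\cdot k)^{-1}$. Hence $V\mapsto2\Re\int(\cG V)_p\,d\nu$ has the symbol $-m_T$, and the total response is $-m$, where
\begin{equation}\label{eq:m}
\boxed{m_T=\frac{H(z_+)-H(z_-)}{2|k|},\qquad m=m_T+\frac{\rho_0}b-\frac{\rho_0}a=m_T-\frac{\rho_0}{2z_+z_-}.}
\end{equation}

\begin{proposition}[Lindhard function of the Bose gas]\label{prop:m}
Let $k\ne0$.

\noindent(i) For real $\omega$, we have $|m_T|\ls\ell(z)/|k|$ and
\begin{equation}\label{eq:Im}
\Im m_T=\frac{\pi\,{\rm sgn}\,\omega}{2|k|}\big(\varphi(z)-\varphi(Z)\big).
\end{equation}
(ii) Let $\omega$ be real and $|k|\le K$. With constants depending on $K$, we have $|m_T|\ls1/z$ for $z>K$, and
\begin{equation}\label{eq:mT-small}
m_T=m_*+O(1),\qquad |m_*|\simeq\frac{\ell(z/Z)}Z,\qquad\text{for }z\le1 .
\end{equation}
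(iii) We have $m\notin(-\ii,0]$ for $\Im\omega\ge0$, $\omega\neq\pm|k|^2$. If $W>0$, then $R(\cdot,k)$ is holomorphic and bounded on $\C_+$. So are $R/a$, $R/b$ and $R/(ab)$ when $\rho_0>0$.
\end{proposition}

\begin{proof}
The function $\varphi_1(s)=\varphi(s)-\frac T{8\pi^2}\log(1+s^{-2})$ is smooth on $\R$, and it is $O(s^{-2})$ at infinity together with its derivatives. Its Cauchy transform $H_1$ is therefore $C^1$ on $\overline{\C_+}$, with $|H_1|+|H_1'|\ls(1+|\zeta|)^{-1}$. Comparing imaginary parts on the real axis, we find
\begin{equation}\label{eq:H}
H(\zeta)=\frac{iT}{4\pi}\log\frac\zeta{\zeta+i}+H_1(\zeta).
\end{equation}
In particular, $|H(s)|\ls\ell(s)$ and $|H'(s)|\ls1/|s|$ for real $s\ne0$. Since $\Im H=-\pi\varphi$, this gives (i).

If $z>K$, then $z_\pm$ have the same sign and the bound on $H'$ gives $|m_T|\ls1/z$. If $z\le1$, then~\eqref{eq:H} gives~\eqref{eq:mT-small} with
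$$m_*=\frac{iT}{8\pi|k|}(\log z_+-\log z_-).$$
Indeed, when $z_\pm$ have the same sign, $Z-z=|k|$ and $\log(Z/z)\simeq(1-z/Z)\ell(z/Z)$. Otherwise $Z+z=|k|$ and $|\log(Z/z)\pm i\pi|\simeq\ell(z/Z)$.

For (iii) we change variables in $H$ and obtain
$$m=\frac{2\rho_0|k|^2}{|k|^4-\omega^2}+\frac1{|k|}\int_0^\ii\left[\varphi\Big(\frac{r-|k|^2}{2|k|}\Big)-\varphi\Big(\frac{r+|k|^2}{2|k|}\Big)\right]\frac{r\,dr}{r^2-\omega^2}.$$
The bracket is positive. Thus $m>0$ if $\omega\in i[0,\ii)$, and $\Im m\ne0$ otherwise, by~\eqref{eq:Im} in the case of real $\omega$. By~\eqref{eq:H}, $m$ is continuous on $\overline{\C_+}\setminus\{\pm|k|^2\}$ and vanishes at infinity. At $\pm|k|^2$ it diverges logarithmically if $\rho_0=0$, and like a simple pole if $\rho_0>0$. The claims on $R=(W^{-1}+m)^{-1}$ follow.
\end{proof}

The linear problem that we have to solve, for causal sources $F$ and $N$ with $N$ real, is
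\begin{equation}\label{eq:linear}
\left\{\begin{array}{rcl}
u&=&\1(t\ge0)e^{it\Delta}u_0+G(V+F),\\[2pt]
V&=&w*\big(2\rho_0\Re u+2\Re\int(\cG V)_p\,d\nu+N\big).
\end{array}\right.
\end{equation}
Put $F_0=F+i\delta_0(t)u_0$. The first line means $a\hat u=\hat V+\hat{F_0}$, and its conjugate means $-b\hat{\overline u}=\hat V+\hat{\overline{F_0}}$. For $\omega\in\C_+$, the system is therefore equivalent to
\begin{equation}\label{eq:solution}
\begin{aligned}
\hat V&=R\hat N+\rho_0\frac Ra\hat{F_0}-\rho_0\frac Rb\hat{\overline{F_0}},\\
\hat u&=\frac Ra\hat N+M\hat{F_0}-\rho_0\frac R{ab}\hat{\overline{F_0}},
\end{aligned}
\end{equation}
where
\begin{equation}\label{eq:M}
M=\frac1a+\frac{\rho_0R}{a^2}=\frac Ra\Big(\frac1W+m_T+\frac{\rho_0}b\Big).
\end{equation}

\subsection{Pointwise bounds on the inverse}

The weight mentioned above is defined by
\begin{equation}\label{eq:Lambda}
\Lambda^2=\frac{(1+Z^{-2/3})\,\ell(z)}{1+|k|}.
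\end{equation}
For a small $\eta>0$, we split the frequencies, up to a null set, into the inner region $I=\{\hat w\ge\eta\}$ and the outer region $O=\{0<\hat w<\eta\}$. Since $\hat w(0)>0$, there is $k_0>0$ independent of $\eta$ such that $|k|\ge k_0$ on $O$. We choose $K=K(\eta)\ge1$ such that $|k|\le K$ on $I$.

We now define a model symbol $D$ and two weights $A$ and $E$. For $k\in I$, we take
$$D=\omega+i|k|,\qquad A=\frac{\ell(z)}{|k|(1+z)},\qquad E=\Lambda^{-1}.$$
For $k\in O$, we take
$$\Gamma=\frac{W^2}{|k|}\,\ell\Big(\frac W{|k|}\Big),\qquad D=\omega-|k|^2-\rho_0W+i\Gamma .$$
The number $\Gamma$ is the order of magnitude of the Landau damping rate. With $\xi=|\omega|-|k|^2-\rho_0W$ and $\theta(s)=\ell(s)(1+|s|)^{-3/5}$, we put
\begin{align*}
A&=\frac1{\sqrt\Gamma}\,\theta\Big(\frac\xi\Gamma\Big)+\frac1{\sqrt W}\,\theta\Big(\frac{|\omega|-|k|^2}W\Big)+\frac1{|k|}\,\theta\Big(\frac{|\omega|-|k|^2}{|k|^2}\Big),\\
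E&=\min(\Lambda^{-1},E_1),\qquad E_1=|k|^{-1}+|\xi|^{-1/10}\,\1(|\xi|\le1).
\end{align*}
Both $A$ and $E$ are even in $\omega$ and in $k$.

\begin{proposition}[Screening and damping]\label{prop:R}
For $\eta$ small enough we have, for almost all $(\omega,k)\in\R\times\R^3$,
\begin{equation}\label{eq:R1}
|R|\ls E^2 .
\end{equation}
If $\rho_0>0$, then also
\begin{equation}\label{eq:R2}
\Big|\frac Ra\Big|+\Big|\frac Rb\Big|\ls AE,\qquad \Big|\frac R{ab}\Big|+\Big|M-\frac1D\Big|+\frac{\Im D}{|D|^2}\ls A^2 .
\end{equation}
\end{proposition}

\begin{proof}
Changing $\omega$ into $-\omega$ turns $(a,b,R)$ into $(-b,-a,\overline R)$. It is thus enough to consider $\omega\ge0$, except for the two terms containing $D$.

\medskip
\noindent\emph{Step 1. The inner region.} In this step the constants may depend on $\eta$. For $z\le1$ we have $Z\le K+1$, hence
$$\ell(z)\ls\Lambda^2\simeq\frac{\ell(z)}{Z^{2/3}}\ls\frac{\ell(z)}{Z\ell(Z)}\le\frac{\ell(z/Z)}Z\ls\frac{\ell(z)}Z .$$
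Let $z\le z_0$ with $z_0$ small. By~\eqref{eq:mT-small}, the sum $W^{-1}+m$ is dominated by $m_*$ if $\rho_0=0$, and by $-\rho_0/(2z_+z_-)$ if $\rho_0>0$. Thus $|R|^{-1}\simeq\ell(z/Z)/Z$ in the first case, and $|R|\simeq zZ$ in the second. In both cases $|R|\ls\Lambda^{-2}$.

For $z\ge z_0$ we have $\Lambda\simeq1$, and we claim that $|R|\ls1$. This is clear for $z\ge z_1$ with $z_1$ large, since $|m|\ls1/z$ there. For $z_0\le z\le z_1$ we use the sign of the imaginary part, as in~\cite{LS2}. In the variables $\zeta=\omega/(2|k|)\ge0$ and $\kappa=|k|$, the function $m$ extends continuously to the compact set
$$\{0\le\kappa\le K,\ \zeta\ge0,\ z_0\le|\zeta-\kappa/2|\le z_1\}.$$
At $\kappa=0$ we have $\Im m=-\frac\pi2\varphi'(\zeta)>0$. Together with Proposition~\ref{prop:m}(iii), this shows that $m$ stays at a positive distance from $(-\ii,0]$ on this set. The claim follows, and~\eqref{eq:R1} holds on $I$.

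Let now $\rho_0>0$ and $\omega\in\R$. We have just seen that $|R|\ls zZ/(1+zZ)$. Since $|a|,|b|\ge2|k|z$ and $|ab|=4|k|^2zZ$, we get
$$\Lambda\Big|\frac Ra\Big|+\Lambda\Big|\frac Rb\Big|\ls\frac{\Lambda Z}{|k|(1+zZ)}\ls A,\qquad \Big|\frac R{ab}\Big|\ls\frac1{|k|^2(1+z^2)}\ls A^2 .$$
Next, $|D|\simeq|k|(1+z)$, which gives $\Im D/|D|^2\ls A^2$. For $z\le1$, the second formula in~\eqref{eq:M} yields
$$|M|+\frac1{|D|}\ls\frac Z{|k|}\Big(1+\frac{\ell(z)}Z\Big)+\frac1{|k|^2}\ls A^2 .$$
For $z\ge1$, the first one yields
$$\Big|M-\frac1D\Big|\le\frac{|D-a|}{|aD|}+\frac{\rho_0|R|}{a^2}\ls\frac1{|k|^2z^2}\ls A^2 .$$

\medskip
\noindent\emph{Step 2. The outer region for $\rho_0=0$.} In Steps 2 and 3, the constants do not depend on $\eta$. On $O$ we have $Z\ge k_0/2$ and $\Lambda^2\simeq\ell(z)/|k|$. By~\eqref{eq:Im}, there is $z_2>0$ such that
\begin{equation}\label{eq:Im-lower}
\Im m_T\simeq|m_T|\simeq\ell(z)/|k|\qquad\text{for }z\le z_2,\ \omega\ge0 .
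\end{equation}
If $\rho_0=0$, it follows that $|R|^{-1}\gtrsim W^{-1}+\Lambda^2$ for $z\le z_2$. The same is true for $z\ge z_2$, where $\Lambda\ls1$ and $W|m_T|\ls\eta$. Since $W\ls|k|^{-2}$, we obtain~\eqref{eq:R1}.

\medskip
\noindent\emph{Step 3. The outer region for $\rho_0>0$.} The ratio $\Gamma/W$ tends to zero uniformly as $\eta\to0$, and $W\ls|k|^{-2}$ implies
\begin{equation}\label{eq:Gamma}
W^{5/2}\ls\Gamma\ls|k|^{-7/2}.
\end{equation}
Let $\omega\ge0$, so that $\xi=a-\rho_0W$ and $D=\xi+i\Gamma$. With $\beta=m_T+\rho_0/b$, we can write
$$R=\frac{aW}{D_1},\qquad M=\frac{1+W\beta}{D_1},\qquad D_1:=\xi+aW\beta .$$
We have $|\beta|\ls\Lambda^2$ and $\ell(z)\ls\ell(W/|k|)\,\ell(a/W)$. Hence
\begin{equation}\label{eq:beta}
W^2\Lambda^2\ls\Gamma\,\ell(a/W),\qquad |aW\beta|\ls|a|W\Lambda^2\ls\Gamma+\frac\Gamma W|\xi| .
\end{equation}
For small $\eta$ we deduce that $|D_1|\ge|\xi|/2-C\Gamma$. When $|\xi|\le4C\Gamma$, we have $a\simeq W$ and $z\simeq W/|k|$, so that $\Im D_1=aW\Im m_T\simeq\Gamma$ by~\eqref{eq:Im-lower}. We conclude that
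$$|D_1|\gtrsim|D|$$
in all cases.

From~\eqref{eq:beta} we now get $\Lambda^2|R|\ls1$. Moreover $|R|\ls W+W^2/|D|$. This is $\ls|k|^{-2}$ when $|D|\ge1$, and $\ls|k|^{-2}+|D|^{-1/5}$ when $|D|\le1$, by~\eqref{eq:Gamma}. Therefore $|R|\ls E_1^2$, and~\eqref{eq:R1} is proved.

The definition of $A$ implies that
\begin{equation}\label{eq:A-lower}
\frac{\Gamma^{1/10}}{|D|^{3/5}}+\frac{\sqrt{\Gamma\,\ell(a/W)}}{|D|}+\frac{|k|}{|\omega|+|k|^2}\ls A .
\end{equation}
The first and third terms are bounded by the first and third terms of $A$. The middle term is bounded by the first one if $|a|\ge\rho_0W/2$. Otherwise $|D|\gtrsim W\ge\Gamma$, and we use the second term of $A$.

Since $|R/a|\ls W/|D|$, the bounds~\eqref{eq:beta} and~\eqref{eq:A-lower} give $|R/a|\ls A\Lambda^{-1}$. By~\eqref{eq:Gamma} we also have
$$\frac W{|D|}\ls\frac{\Gamma^{1/10}}{|D|^{3/5}}\cdot\frac{\Gamma^{3/10}}{|D|^{2/5}}\ls AE_1,$$
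where the last factor is bounded by $|D|^{-1/10}$ if $|D|\le1$, and by $C|k|^{-1}$ if $|D|\ge1$. Thus $|R/a|\ls AE$. As $E\ls|k|$, we have $E/b\ls A$, and therefore $|R/b|\ls AE$ and $|R/(ab)|\ls A^2$. Finally,
$$\Big|M-\frac1D\Big|=\frac{|i\Gamma+W\beta(i\Gamma-\rho_0W)|}{|D_1D|}\ls\frac{\Gamma\,\ell(a/W)}{|D|^2}\ls A^2,$$
and $\Gamma/|D|^2\ls A^2$ for the same reason.

For $\omega<0$ we have $|D|\ge|a|=|\omega|+|k|^2$. Hence $|M-1/D|$ and $\Gamma/|D|^2$ are bounded by $C(W+|R|)/a^2\ls|k|^2/a^2\ls A^2$.
\end{proof}

\subsection{Space-time estimates}

We first check that the damped mode disperses. Let $\phi_\eta$ be smooth, with $\phi_\eta(s)=s$ for $s\le\eta$, $\phi_\eta'=0$ for $s\ge\sqrt\eta$, $0\le\phi_\eta'\le1$ and $|s\phi_\eta''|\le C/|\log\eta|$. Define
$$\Omega(k)=|k|^2+\rho_0\,\phi_\eta(\hat w(k)),$$
so that $\xi=|\omega|-\Omega$ on $O$. Since $\hat w\ge0$ has bounded derivatives, Taylor's formula gives $|\nabla\hat w|^2\le C\hat w$ and $\nabla^2\hat w\ge-C\sqrt{\hat w}$. It follows that
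$$\nabla^2\Omega\ge2-C\big(\eta^{1/4}+|\log\eta|^{-1}\big).$$
We fix $\eta$ once and for all, so that Proposition~\ref{prop:R} holds and $\nabla^2\Omega\ge1$. Then
\begin{equation}\label{eq:dispersive}
\big\|e^{-it\Omega(-i\nabla)}\big\|_{L^1\to L^\ii}\ls|t|^{-3/2}.
\end{equation}
For $|t|\le1$, this is because $\phi_\eta(\hat w)$ is the Fourier transform of an integrable function. For $|t|\ge1$ it follows by stationary phase, since $\Omega$ is uniformly convex and its derivatives of order $\ge2$ are bounded.

By the usual $TT^*$ argument,~\eqref{eq:dispersive} implies the Strichartz estimates for the pair $L^4_tL^3_x$, also for functions with values in a Hilbert space $\gK$. We use them in the following form. For a function $f$ of time, let
$$[f]_2^2=\sup_{t_0<t_1<\cdots<t_n}\sum_i\norm{f(t_{i+1})-f(t_i)}^2.$$
If $f:\R\to L^2(\R^3,\gK)$ is continuous and vanishes at $-\ii$, then
\begin{equation}\label{eq:V2}
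\big\|e^{-it\Omega(-i\nabla)}f(t)\big\|_{L^4_tL^3_x(\gK)}\ls[f]_2 .
\end{equation}
This is the embedding $V^2\subset U^4$ of~\cite{KT} and~\cite[Sec. 2]{HHK}. It also holds with $\Omega$ replaced by $-\Omega$ or $\pm|k|^2$. For a scalar function $f$ with spectrum in $[-L,L]$, we have
\begin{equation}\label{eq:band}
[f]_2\ls L^{1/2}\norm f_{L^2}.
\end{equation}
To see this, sum the inequality $|f(t)-f(s)|^2\ls\int_s^t(L|f|^2+L^{-1}|f'|^2)$, which is Cauchy--Schwarz for $t-s\le1/L$ and Sobolev for $t-s\ge1/L$.

We also need a bound adapted to low frequencies. If $|B(\omega,k)|\le\vartheta(z)/|k|$, then the multiplier $B$ satisfies
\begin{equation}\label{eq:weakL4}
\norm B_{L^2_{t,x}\to L^4_{t,x}}\ls\norm\vartheta_{L^4(\R_+)}.
\end{equation}
Indeed, $d\omega\le8|k|\,dz$ for fixed $k$, so the set $\{|B|>s\}$ has measure at most $Cs^{-4}\norm\vartheta_{L^4}^4$. Symbols in weak $L^4$ map $L^2$ to $L^4$, by H\"ormander's theorem~\cite[Thm. 1.11]{Hor}.

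We can now define our spaces. Potentials and densities are measured with the dual norms
$$\norm V_{\cX}=\|E^{-1}\hat V\|_{L^2},\qquad \norm N_{\cX'}=\|E\hat N\|_{L^2}.$$
Since $\Lambda\le E^{-1}\le\Lambda+|k|$, the Schwartz functions form a dense subspace of $\cX$. Wave functions belong to the space $\cY(\gK)$ of the sums $y=y_1+y_2$, where $y_1\in L^4_{t,x}(\gK)$ has spatial frequencies $|k|\le K$ and $y_2\in L^4_tL^3_x(\gK)$. Its norm is the infimum of $\norm{y_1}_{L^4_{t,x}}+\norm{y_2}_{L^4_tL^3_x}$. For source terms we use
$$\norm F_{\cY^\sharp}=\norm F_{L^{4/3}_tL^{3/2}_x}+\norm{\chi F}_{L^{4/3}_{t,x}},$$
where $\chi=\chi(-i\nabla)$ is a smooth radial cutoff, equal to $1$ for $|k|\le K$ and to $0$ for $|k|\ge2K$. Thus $|\langle F,y\rangle|\le\norm F_{\cY^\sharp}\norm y_{\cY}$.

\begin{lemma}\label{lem:AE}
The multiplier $A$ maps $L^2_{t,x}$ to $\cY$ and $\cY^\sharp$ to $L^2_{t,x}$, and
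\begin{equation}\label{eq:A-int}
\int_\R A(\omega,k)^2\,d\omega\ls1+|k|^{-1}.
\end{equation}
Furthermore, $\cX$ is continuously embedded in $L^2_t(H^{-1/2}\cap L^{12/5}\cap L^3)$.
\end{lemma}

\begin{proof}
The bound~\eqref{eq:A-int} holds because $\ell(z)/(1+z)$ and $\theta$ are square integrable. On $I$, the bound $L^2\to L^4_{t,x}$ is~\eqref{eq:weakL4}.

On $O$ we separate the two signs of $\omega$. We are left with symbols bounded by $\delta^{-1/2}\theta((\omega-\Omega_1)/\delta)$, where $\delta=\delta(k)>0$ and $\Omega_1$ is $\pm\Omega$ or $\pm|k|^2$. Let $y$ be the image of $h\in L^2$ under such a multiplier, and let $f(t,k)$ be the spatial transform of $y$ multiplied by $e^{it\Omega_1(k)}$. For fixed $k$, we decompose $f$ into pieces with $|\omega-\Omega_1|\simeq2^j\delta$ and apply~\eqref{eq:band}. This gives
$$[f(\cdot,k)]_2\ls\sum_{j\in\mathbb Z}2^{j/2}\theta(2^j)\,\|\hat h(\cdot,k)\|_{L^2}\ls\|\hat h(\cdot,k)\|_{L^2}.$$
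Squaring and integrating in $k$, we get $[f]_2\ls\norm h_{L^2}$. By the Riemann--Lebesgue lemma and dominated convergence, $f$ is continuous in $L^2$ and vanishes at $\pm\ii$. Hence $y\in L^4_tL^3_x$ by~\eqref{eq:V2}. The bound $\cY^\sharp\to L^2$ follows by duality, separately on $I$ and $O$.

We have $\cX\subset L^2_tH^{-1/2}$ since $E^2\le1+|k|$. Let $r\in\{12/5,3\}$. On $I$, the bound in $L^2_tL^r_x$ is Bernstein's inequality. On $O$, the term $|k|^{-1}$ of $E_1$ is handled by the Sobolev inequality. For the other term, put $\alpha=3(1/2-1/r)\in[1/4,1/2]$. By~\eqref{eq:dispersive}, the multiplier $e^{-(\omega\mp\Omega)^2/L^2}$ is the convolution in time with an operator whose norm from $L^{r'}$ to $L^r$ is at most $CLe^{-L^2t^2/4}|t|^{-\alpha}$. The integral of this function is $CL^\alpha$. By $TT^*$, the projection on $\{k\in O,\ |\xi|\le L\}$ therefore maps $L^2$ to $L^2_tL^r_x$ with norm $\ls L^{\alpha/2}$. Since $\alpha/2\ge1/8>1/10$, we can sum over dyadic $L\le1$.
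\end{proof}

\begin{proposition}[Solution of the linear problem]\label{prop:linear}
Let $u_0\in\cH'$, and let $F\in\cY^\sharp$ and $N\in\cX'$ be causal, with $N$ real. Then~\eqref{eq:solution}, taken for real $\omega$, defines a causal solution of~\eqref{eq:linear}, with $V$ real and
$$\norm V_{\cX}+\norm u_{\cY}+\sup_t\norm{u(t)}_{\cH}\ls\norm{u_0}_{\cH'}+\norm F_{\cY^\sharp}+\norm N_{\cX'}.$$
Moreover, $\norm{u(t)}_{\cH}\to0$ as $t\to\ii$.
\end{proposition}

\begin{proof}
Let $n$ denote the right side of the estimate. By Lemma~\ref{lem:AE}, the functions $A\hat{F_0}$ and $A\hat{\overline{F_0}}$ have $L^2$ norm $\ls n$. Proposition~\ref{prop:R} then gives $\norm V_\cX\ls n$, and $V$ is real by the symmetry of~\eqref{eq:solution}. If $\rho_0>0$, it also gives
$$\hat u=D^{-1}\hat{F_0}+A\hat h,\qquad \norm h_{L^2}\ls n .$$
The second term is bounded in $\cY$ by Lemma~\ref{lem:AE}. By~\eqref{eq:A-int}, it is bounded in $L^\ii_t\cH$. It tends to zero in $\cH$ by the Riemann--Lebesgue lemma for fixed $k$ and dominated convergence.

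For $t\ge0$, the first term equals
\begin{equation}\label{eq:model}
S(t)u_0-i\int_0^tS(t-s)F(s)\,ds,
\end{equation}
where $S(t)$ has the symbol $e^{-t|k|}$ on $I$ and $e^{-t(\Gamma+i\Omega)}$ on $O$. These are contractions on $\cH$ which tend strongly to zero. Put $S(-t)=S(t)^*$. The Fourier transform of $S$ in time is $2\Im D/|D|^2\ls A^2$. By Lemma~\ref{lem:AE}, the map $u_0\mapsto S(\cdot)u_0$ is thus bounded from $\cH'$ to $\cY$, and the convolution with $S$ is bounded from $\cY^\sharp$ to $\cY$. Since $4/3<4$, the Christ--Kiselev lemma~\cite{CK}, applied separately on $I$ and $O$, gives the same bound for the retarded integral in~\eqref{eq:model}. The dual of the bound from $\cH'$ to $\cY$ is
$$\Big\|\int_{t_0}^tS(t-s)F(s)\,ds\Big\|_{\cH}\ls\norm{\1(s\ge t_0)F}_{\cY^\sharp}.$$
Taking $t_0=0$, we see that~\eqref{eq:model} is bounded in $\cH$. Taking $t_0$ large and using $S(t-t_0)\to0$, we see that it tends to zero.

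It remains to check causality. Fix $k$ outside a null set. As functions of $\omega$, $\hat{F_0}$ and $\hat{\overline{F_0}}$ belong to $L^4+L^\ii$. The function $\hat N$ belongs to $L^2+L^{3/2}$, because $E^{-1}$ is bounded apart from logarithmic singularities. After division by $\omega+i$, all three are in $L^{3/2}$ and are transforms of causal functions. They thus belong to the Hardy space $H^{3/2}(\C_+)$.

By Proposition~\ref{prop:m}(iii), the multipliers in~\eqref{eq:solution} are in $H^\ii(\C_+)$, with the exception of $M$. By~\eqref{eq:M} and~\eqref{eq:H}, the latter has only a logarithmic singularity at $|k|^2$ and is $O(|\omega|^{-1})$ at infinity, so $M\in H^6(\C_+)$. Hence $\hat V/(\omega+i)$ and $\hat u/(\omega+i)$ belong to $H^{3/2}+H^{6/5}$. This shows that $V$ and $u$ are causal and that~\eqref{eq:solution} holds on $\C_+$, where it is equivalent to~\eqref{eq:linear}.
\end{proof}

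\section{Higher order terms}\label{sec:higher}

\subsection{The first order perturbation of the cloud}

All the nonlinear terms involving $\gamma_T$ are controlled by one estimate.

\begin{proposition}[Strichartz estimate for the cloud]\label{prop:cloud}
We have
$$\norm{\cG V}_{\cY(\gH)}\ls\|\Lambda\hat V\|_{L^2}\le\norm V_{\cX},$$
and the same bound holds for the advanced propagator $\cG^*$.
\end{proposition}

The proof rests on two lemmas. For bounded momentum distributions, the gain of half a derivative in the first one is due to Collot and de Suzzoni~\cite{CdS1,CdS2}.

\begin{lemma}\label{lem:half}
If $\hat V\in C_c^\ii(\R\times(\R^3\setminus\{0\}))$, then
\begin{align}
\norm{\cG V}_{L^\ii_tL^2_x(\gH)}+\norm{\cG V}_{L^4_tL^3_x(\gH)}&\ls\big\||k|^{-1/2}\ell(z)^{1/2}\hat V\big\|_{L^2},\label{eq:half1}\\
\norm{\cG V}_{L^4_{t,x}(\gH)}&\ls\big\||k|^{-1/4}\ell(z)^{1/2}\hat V\big\|_{L^2}.\label{eq:half2}
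\end{align}
\end{lemma}

\begin{proof}
We first show that, for $h\in L^2(\R)$ and disjoint bounded intervals $J_i$,
\begin{equation}\label{eq:RdF}
\sum_i\int_\R\varphi(s)\,\big|\hat{\1_{J_i}h}(s)\big|^2ds\ls\int_\R\ell(s)\,|\hat h(s)|^2ds .
\end{equation}
This is a weighted inequality of Rubio de Francia type (see~\cite{DFPR} for general results), which has a short proof in our case. We have $\varphi\ls1+\sum_n\1_{[-n,n]}$, where $n\le1$ is dyadic, and Plancherel's formula takes care of the constant. For each $n$ we write $h=h_{<2n}+\sum_{\zeta\ge2n}h_\zeta$ with $\zeta$ dyadic, by restricting $\hat h$ to $|s|<2n$ and to $\zeta\le|s|<2\zeta$. By Plancherel, the first pieces contribute at most
$$C\sum_n\norm{h_{<2n}}^2_{L^2}\ls\int\ell\,|\hat h|^2 .$$
For $|s|\le n\le\zeta/2$, the function $e^{its}h_\zeta(t)$ has its spectrum in $\{\zeta/2\le|\cdot|\le3\zeta\}$. Applying~\eqref{eq:band} to its primitive in $L^2$, we get $\sum_i|\hat{\1_{J_i}h_\zeta}(s)|^2\ls\zeta^{-1}\norm{h_\zeta}^2_{L^2}$. The other pieces thus contribute at most
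$$C\sum_n\Big(\sum_{\zeta\ge2n}(n/\zeta)^{1/2}\norm{h_\zeta}_{L^2}\Big)^2\ls\norm h_{L^2}^2,$$
by Young's inequality. This proves~\eqref{eq:RdF}.

Let $f_p(t)=e^{-it\Delta}G(e_pV)(t)$, and let $V_k(t)$ be the spatial transform of $V$. The squared norm in $L^2_x(\gH)$ of the increment of $f$ over an interval $J$ is
$$\frac1{(2\pi)^3}\int_{\R^3}dk\int_\R ds\,\varphi(s)\Big|\int_Je^{2it|k|s}\,e^{it|k|^2}V_k(t)\,dt\Big|^2 .$$
We apply~\eqref{eq:RdF} for each $k$, in the variable $2|k|t$, and find
$$[f]_2^2\ls\iint\frac{\ell(z_-)}{|k|}|\hat V|^2\,d\omega\,dk .$$
Since $\ell(z_-)\le\ell(z)$ and $|e_p|=1$, the bound~\eqref{eq:half1} follows from~\eqref{eq:V2}. To get~\eqref{eq:half2}, we apply it to $|\nabla|^{1/4}V$. We then use that $\cG$ commutes with $|\nabla|^{1/4}$, which has an inverse bounded from $L^3$ to $L^4$.
\end{proof}

For $|k|\ll z$, these bounds lose a power of $|k|$. The next one does not. It uses that the particles move in different directions, and it is a quantum analogue of the estimates on the X-ray transform~\cite{Drury}.

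\begin{lemma}\label{lem:Xray}
Let $\nu_1$ be a finite measure on $\R^3$ with density at most $c_1$, whose one-dimensional marginals have densities at most $c_2$. For $V$ as in Lemma~\ref{lem:half},
$$\norm{\cG V}_{L^4_{t,x}(L^2(d\nu_1))}\le Cc_1^{1/8}c_2^{3/8}\norm V_{L^2_{t,x}}.$$
\end{lemma}

\begin{proof}
By the Littlewood--Paley inequality $\norm y_{L^4}^2\ls\sum_\lambda\norm{P_\lambda y}_{L^4}^2$, we may assume that $V$ has frequencies $|k|\simeq\lambda$ and norm one. For dyadic $\tau>0$, let $y_\tau$ be the part of $\cG V$ coming from $\tau\le t-s<2\tau$. Plancherel's formula in the variable $p\cdot k/|k|$ gives
$$\norm{y_\tau(t)}^2_{L^2_x(L^2(d\nu_1))}\ls\frac{c_2}\lambda\int_{t-2\tau}^{t-\tau}\norm{V(s)}_{L^2}^2ds .$$
Hence $\norm{y_\tau}_{L^2_{t,x}}\ls(c_2\tau/\lambda)^{1/2}$ and, by Bernstein's inequality, $\norm{y_\tau}_{L^\ii_{t,x}}\ls c_2^{1/2}\lambda$.

On the other hand, the explicit kernel of $e^{it\Delta}$ and Plancherel's formula in $p$ give, for every $x$,
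$$\int_{\R^3}\big|e^{it\Delta}(fe^{ip\,\cdot})(x)\big|^2dp=C|t|^{-3}\norm f_{L^2}^2 .$$
Integrating over $s$, we deduce that $\norm{y_\tau}_{L^\ii_{t,x}}\ls c_1^{1/2}\tau^{-1}$. By H\"older's inequality,
$$\norm{y_\tau}_{L^4_{t,x}}\ls\min\Big(c_2^{1/2}(\tau\lambda)^{1/4},\ (c_1c_2)^{1/4}(\tau\lambda)^{-1/4}\Big),$$
and we conclude by summing over $\tau$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cloud}]
We first take $\hat V\in C_c^\ii$, supported away from $\{k=0\}$, from $\{z=0\}$ and from the boundaries of the regions below. Such functions are dense for the norm $\|\Lambda\hat V\|_{L^2}$.

For the part of $V$ with $|k|>K$, we use~\eqref{eq:half1}. For the part with $|k|\le K$ and $|\omega|\le2|k|^2$, we use~\eqref{eq:half2}, noting that $Z\simeq|k|$ there. We are left with the region $|k|\le K$, $|\omega|>2|k|^2$, in which $Z\le3z$. We split it according to $\zeta\le z<2\zeta$ for dyadic $\zeta<1$, and to $z\ge1$ for $\zeta=1$. The corresponding pieces satisfy
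$$\norm{V_\zeta}_{L^2}\ls\zeta^{1/3}\|\Lambda\hat V\|_{L^2}.$$

The restriction of $\nu$ to $|p|>\zeta/2$ satisfies the assumptions of Lemma~\ref{lem:Xray} with $c_1\ls\zeta^{-2}$ and $c_2\le\varphi(\zeta/2)\ls\ell(\zeta)$. The momenta $|p|\le\zeta/2$ have total mass $\ls\zeta$, and they are not resonant: $|a-2p\cdot k|\ge|k|z$ on the support of $\hat{V_\zeta}$. For each of them,~\eqref{eq:weakL4} with $\vartheta(z)=z^{-1}\1(z\ge\zeta)$ gives
$$\norm{(\cG V_\zeta)_p}_{L^4_{t,x}}\ls\zeta^{-3/4}\norm{V_\zeta}_{L^2}.$$
By Minkowski's inequality, we obtain altogether
$$\norm{\cG V_\zeta}_{L^4_{t,x}(\gH)}\ls\zeta^{-1/4}\ell(\zeta)\norm{V_\zeta}_{L^2}\ls\zeta^{1/12}\ell(\zeta)\|\Lambda\hat V\|_{L^2},$$
which is summable.

By~\eqref{eq:half1} we also have $\norm{\cG V}_{L^\ii_t\cH(\gH)}\ls\|\Lambda\hat V\|_{L^2}$. The extension of $\cG$ by density is therefore the unique solution of $(i\partial_t+\Delta+2ip\cdot\nabla)y_p=V$ which tends to zero in $\cH(\gH)$ at $-\ii$. In particular, it is given by Duhamel's formula when $V$ is causal or in the Schwartz class. The bound on $\cG^*$ follows by time reversal and complex conjugation, since $\nu$ and $\Lambda$ are even.
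\end{proof}

\subsection{The quadratic terms}

\begin{lemma}\label{lem:quadratic}
For every Hilbert space $\gK$ and $y,y'\in\cY(\gK)$, we have
\begin{equation}\label{eq:products}
\norm{Vy}_{\cY^\sharp}\ls\norm V_\cX\norm y_\cY,\qquad \norm{\langle y,y'\rangle_\gK}_{\cX'}\ls\norm y_\cY\norm{y'}_\cY .
\end{equation}
For causal $\Phi\in\cY^\sharp(\gH)$, we have
\begin{equation}\label{eq:dual}
\norm{\cG\Phi}_{L^4_tL^3_x(\gH)}+\Big\|\int(\cG\Phi)_p\,d\nu\Big\|_{\cX'}\ls\norm\Phi_{\cY^\sharp}.
\end{equation}
\end{lemma}

\begin{proof}
Write $y=y_1+y_2$ as in the definition of $\cY$. By Lemma~\ref{lem:AE}, $V\in L^2_t(L^{12/5}\cap L^3)$. H\"older's inequality then gives
$$Vy_2\in L^{4/3}_t(L^{4/3}\cap L^{3/2}),\qquad Vy_1\in L^{4/3}_tL^{3/2}_x .$$
Only the frequencies $|k|\le3K$ of $V$ contribute to $\chi(Vy_1)$. This part of $V$ is in $L^2_{t,x}$, so $\chi(Vy_1)\in L^{4/3}_{t,x}$. This proves the first bound in~\eqref{eq:products}. The second one is its dual, since
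$$\Big|\iint V\langle y,y'\rangle_\gK\Big|\le\norm y_\cY\norm{Vy'}_{\cY^\sharp}.$$

The first bound in~\eqref{eq:dual} is the inhomogeneous Strichartz estimate for the $\gH$-valued function $(e_p\Phi_p)$. For the second one, we take a Schwartz function $h$ and use Proposition~\ref{prop:cloud}:
$$\Big|\Big\langle h,\int(\cG\Phi)_p\,d\nu\Big\rangle\Big|=|\langle\cG^*h,\Phi\rangle|\ls\norm h_\cX\norm\Phi_{\cY^\sharp}.\qedhere$$
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We encode $Q_0$ in the $\ell^2$-valued causal function
$$\Xi_0=\1(t\ge0)\big(|\lambda_j|^{1/2}e^{it\Delta}f_j\big)_j .$$
By~\eqref{eq:ONS}, we have $\norm{\Xi_0}_{L^4_tL^3_x(\ell^2)}^2\ls\norm{Q_0}_{\gS^{6/5}}$. Let $\sigma$ be the multiplication by $({\rm sgn}\,\lambda_j)$ on $\ell^2$.

\medskip
\noindent\emph{Existence.} We work in the real Banach space of causal quadruples
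$$X=(V,u,v,\Xi)\in\cX\times\cY(\C)\times\cY(\gH)\times L^4_tL^3_x(\ell^2),\qquad V\text{ real}.$$
To such an $X$ we associate the sources
$$F=Vu,\qquad N=\rho_0|u|^2+|v|_\gH^2+\langle\Xi,\sigma\Xi\rangle_{\ell^2}+2\Re\int\big(\cG(Vv)\big)_p\,d\nu .$$
Let $(V',u')$ be the solution of~\eqref{eq:linear} given by Proposition~\ref{prop:linear}, and set
$$v'=\cG V'+\cG(Vv),\qquad \Xi'=\Xi_0+G(V\Xi).$$
By Propositions~\ref{prop:linear} and~\ref{prop:cloud}, Lemma~\ref{lem:quadratic} and the Strichartz estimate for $G$, the map $X\mapsto X'=(V',u',v',\Xi')$ has the form $X'=X_0+\mathcal B(X,X)$. Here $\mathcal B$ is a bounded bilinear map, whose norm depends only on $T$, $\rho_0$ and $w$, and
$$\norm{X_0}\ls\norm{u_0}_{\cH'}+\norm{Q_0}^{1/2}_{\gS^{6/5}}.$$
For $\epsilon_0$ small, this map is a contraction on the ball of radius $2\norm{X_0}$. Its fixed point satisfies $\norm X\ls\sqrt\epsilon$. The sources $F$, $N$ and $Vv$ then have norms $\ls\epsilon$, and Proposition~\ref{prop:linear} and Lemma~\ref{lem:AE} give~\eqref{eq:stability} and~\eqref{eq:damping}.

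We check that the fixed point is a solution. It satisfies the integral form of~\eqref{eq:uv}, the equation $\Xi=\Xi_0+G(V\Xi)$, and~\eqref{eq:V} with $\langle\Xi,\sigma\Xi\rangle$ as its last term. Since $V\in L^2_tH^{-1/2}$, Duhamel's formula shows that $u$ and $v$ are locally bounded in time with values in $H^{-1/2}$. The quadratic terms in~\eqref{eq:V} belong to $L^2_t(L^2+L^{3/2})\subset L^2_tH^{-1/2}$. By~\eqref{eq:w}, convolution with $w$ maps $H^{-1/2}$ to $H^{3/2}\subset L^2\cap L^3$. Hence $V\in L^2_{t,\rm loc}(L^2\cap L^3)$. The Strichartz estimates now show that $u$ and $v$ belong to $C^0_tL^2_x\cap L^4_{t,\rm loc}L^3_x$. By uniqueness for the linear Schr\"odinger equation, they are the functions defined in~\eqref{eq:uv}, and $\Xi_j=|\lambda_j|^{1/2}U_Vf_j$.

\medskip
\noindent\emph{Uniqueness.} Let $V$ and $V'$ be the potentials of two solutions with the same initial datum, and let $Y=(u,v,\Xi)$ and $Y'$ be the associated functions. By~\eqref{eq:ONS} and the Hilbert-valued Strichartz estimates, $Y$ and $Y'$ belong to $L^4_{t,\rm loc}L^3_x$. Assume that $V=V'$ on $[0,t_0]$ for some $t_0\ge0$. On $J=[t_0,t_0+\tau]$, put
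\begin{align*}
d&=\norm{V-V'}_{L^2(J,L^2\cap L^3)},\\
\delta&=\tau^{1/2}+\norm Y_{L^4(J,L^3)}+\norm{Y'}_{L^4(J,L^3)}+\norm{V'}_{L^2(J,L^3)}.
\end{align*}
Then $\delta\to0$ as $\tau\to0$. For small $\tau$, the Strichartz estimates give
$$\norm{Y-Y'}_{L^\ii(J,L^2)}+\norm{Y-Y'}_{L^4(J,L^3)}\ls\delta d .$$
The difference of the two densities in~\eqref{eq:V} is therefore $\ls\delta^2d$ in $L^2(J,L^2+L^{3/2})$. Thus $d\ls\delta^2d$, and $d=0$ for small $\tau$. It follows that $V=V'$ for all times.

\medskip
\noindent\emph{Scattering.} Let $\cW(t)=e^{-it\Delta}U_V(t)$. By~\eqref{eq:stability} and~\eqref{eq:wave},
$$\norm{\cW(t)-\cW(s)}_{\gS^6}\ls\norm V_{L^2([s,t],L^3)} .$$
Hence $\cW(t)-1$ converges in $\gS^6$, and the limit $\cW_+$ of $\cW(t)$ is unitary. The identity
$$e^{-it\Delta}(\gamma(t)+i)^{-1}e^{it\Delta}=\cW(t)(\gamma(0)+i)^{-1}\cW(t)^*$$
gives~\eqref{eq:scattering}. The operator $B=(\gamma_++i)^{-1}-(\gamma_T+i)^{-1}$ is compact, because $\cW_+-1$ and $Q_0$ are. Since $\gamma_T$ commutes with $\Delta$, we have
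$$(\gamma(t)+i)^{-1}-(\gamma_T+i)^{-1}=e^{it\Delta}Be^{-it\Delta}+o(1)$$
in norm. The right side tends strongly to zero, as $e^{-it\Delta}$ tends weakly to zero.

Negative times are obtained from the symmetry $(\psi,\gamma)(t)\mapsto(\overline\psi,\overline\gamma)(-t)$, which preserves the equilibrium and all our norms.
\end{proof}

\end{document}
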